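\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbf{Div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mat}{\operatorname{Mat}}

\title[$k$-divergence for diagonal flows]{Divergent and $k$-divergent lattices for arbitrary diagonal flows}
\author{Claude}
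\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every one-parameter diagonal flow on the space of unimodular lattices in $\R^d$, $d\ge3$, we compute the Hausdorff and packing dimensions of the set of $k$-divergent lattices. The index $k$ may be any nonnegative integer, or any countable ordinal, and the answer does not depend on it. For $k=0$ this determines the dimension of the set of divergent trajectories in the Riemannian metric. We also determine the dimension of the set of weighted singular $m\times n$ matrices for all weights.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{$k$-divergence and its transfinite extension}
Let $X$ be a locally compact separable metric space with a continuous action of $\R_{\ge0}$ or $\Z_{\ge0}$. For $x\in X$, let $D(x)$ be the set of limits of the orbit of $x$ along sequences of times tending to infinity.

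\begin{defn}
Define recursively, for every ordinal $\alpha$,
\[
\D(\alpha):=\Big\{x\in X: D(x)\subset\bigcup_{\beta<\alpha}\D(\beta)\Big\}\smallsetminus\bigcup_{\beta<\alpha}\D(\beta).
\]
A point of $\D(\alpha)$ is called \emph{$\alpha$-divergent}, and $\alpha$ is its \emph{rank}.
\end{defn}

Thus $\D(0)$ consists of the points with divergent orbit. In general, the rank of $x$ is the least ordinal exceeding the ranks of all points of $D(x)$. For finite $k$, the set $\D(k)$ is the set of $k$-divergent points introduced by Lachman, Rao, Shapira and Yifrach \cite{LRSY}. Only countable ranks occur, because a well-founded Borel relation has countable rank \cite[Theorem 31.1]{Ke}.

A point is \emph{divergent on average} if, for each compact set, the times at which its orbit visits that set have density zero.

\subsection{Results in the space of lattices}
Let $d\ge3$, let $G=\SL_d(\R)$, and let $X_d=G/\SL_d(\Z)$ carry a Riemannian metric. Up to a permutation of coordinates and a linear change of time, every nontrivial one-parameter diagonal subgroup of $G$ has the form
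\begin{equation}\label{eq:flow}
a_t=\diag(e^{r_1t},\dots,e^{r_mt},\underbrace{1,\dots,1}_{n_0},e^{-s_1t},\dots,e^{-s_nt}),
\end{equation}
where $n_0\ge0$, $r_1\ge\dots\ge r_m>0$, $s_1\ge\dots\ge s_n>0$ and $\sum r_i=\sum s_j=1$. List the $mn$ numbers $r_i+s_j$, with multiplicity, as $\chi_1\ge\chi_2\ge\cdots$. Define $h\ge0$ and $\kappa$ by
\begin{equation}\label{eq:kappa}
\chi_1+\dots+\chi_h<1\le\chi_1+\dots+\chi_{h+1},\qquad
\kappa:=h+\frac{1-(\chi_1+\dots+\chi_h)}{\chi_{h+1}}.
\end{equation}

Most is known about the \emph{unweighted} flow, where $n_0=0$, $r_i=1/m$ and $s_j=1/n$, so that $\kappa=mn/(m+n)$. For this flow, $\D(0)$ has Hausdorff codimension $\kappa$ by \cite{C,CC,KKLM,DFSU}. The main theorem of \cite{LRSY} gives the same codimension for $\D(k)$, $1\le k<\infty$. That theorem also covers $d=2$, where there is only one flow; we do not treat $d=2$ here.

For a general flow, Solan \cite[Corollaries 2.32 and 2.34]{So} computed the dimension of the divergent trajectories in a nonstandard metric adapted to $a_t$, and deduced bounds in the Riemannian metric. The exact Riemannian dimension was left open \cite[Conjecture 3.2]{So}. Related bounds on entropy in the cusp are due to Mor \cite{Mo}. Our main result covers every flow and every rank.

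\begin{thm}\label{thm:main}
Let $d\ge3$ and let $a_t$ be any flow \eqref{eq:flow}. For every countable ordinal $\alpha\ge0$,
\[
\dim_H\D(\alpha)=\dim_P\D(\alpha)=\dim X_d-\kappa,
\]
where $\dim_H$ and $\dim_P$ denote Hausdorff and packing dimension. The set of lattices that diverge on average has the same dimensions.
\end{thm}

The expression \eqref{eq:kappa} has the form of the Kaplan--Yorke formula, or of Falconer's formula for generic self-affine sets \cite{F}. It equals $1/(r_1+s_1)$ when $m=1$ or $n=1$, but not in general. For instance, $r=s=(\frac25,\frac3{10},\frac3{10})$ gives $\kappa=\frac97$, while $1/(r_1+s_1)=\frac54$.

\subsection{Weighted Diophantine approximation}
Suppose $n_0=0$, and put $u_A=\left(\begin{smallmatrix}I_m&A\\0&I_n\end{smallmatrix}\right)$ for $A\in\Mat_{m\times n}(\R)$. The matrix $A$ is \emph{$(r,s)$-singular} if, for every $\varepsilon>0$ and all sufficiently large $Q$, the system
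\[
|(Aq+p)_i|\le\varepsilon Q^{-r_i}\quad(i\le m),\qquad |q_j|\le\varepsilon Q^{s_j}\quad(j\le n)
\]
has a nonzero integer solution $(p,q)$. By Dani's correspondence \cite{Da}, this says that $u_A\Z^d\in\D(0)$. For unequal weights the matrices $u_A$ form only part of the expanding horospherical subgroup, so the next result is not a formal consequence of Theorem \ref{thm:main}.

\begin{thm}\label{thm:matrices}
Let $d=m+n\ge3$. For all positive weights $r,s$, every $x\in X_d$ and every countable ordinal $\alpha$, the sets
\[
\{A:u_Ax\in\D(\alpha)\}\quad\text{and}\quad\{A:u_Ax\text{ diverges on average}\}
\]
have Hausdorff and packing dimension $mn-\kappa$. In particular, the set of $(r,s)$-singular matrices has Hausdorff and packing dimension $mn-\kappa$.
\end{thm}

The dimension of the weighted singular matrices was asked for in \cite[\S5.7]{DFSU}; see also \cite[Question 3.3]{So}. For unequal weights it was known when $\min(m,n)=1$. Liao, Shi, Solan and Tamam \cite{LSST} treated vectors in the plane. In higher dimension the lower bound is due to Kim and Park \cite{KP}, and the upper bound to Yang and Zhu \cite{YZ}. Mirzadeh \cite{Mi} then treated packing dimension and divergence on average for vectors. For matrices, Aggarwal and Ghosh \cite{AG} proved that the packing codimension is at least $\min(mr_m,ns_n)/(r_1+s_1)$.

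Both theorems follow from Lemma \ref{lem:escape} and Corollaries \ref{cor:lower} and \ref{cor:upper}. For the lower bound we concatenate cusp excursions, each carried by one short vector. Constructions of this general kind appear in \cite{C,CC,LSST,KP,Mi}. The new difficulty is that many excursions could accumulate along the most expanded directions. We prevent this by maintaining a multiplicative Diophantine condition on the lattice modulo its short vector. The key step is Lemma \ref{lem:select}, which selects the next vector so that the condition survives.

For the upper bound we use integral inequalities, following \cite{EMM,KKLM}. We obtain the sharp rate by summing over boxes of all shapes in the definition of the height function.

\section{Notation and invariance properties}\label{sec:notation}

Unless stated otherwise, the constants in $O(\cdot)$, $\ll$ and $\asymp$ depend only on the flow. Norms of vectors are Euclidean, and $\lambda_i(x)$ are the successive minima of $x$. We freely use standard geometry of numbers \cite{Ca}. In particular, if $x\in X_d$ has successive minima $\ell_1\le\dots\le\ell_d$ with respect to a symmetric convex body $K$, then $x$ has a basis in $O(\ell_d)K$, and
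\begin{equation}\label{eq:mink}
\ell_1\cdots\ell_d\asymp\vol(K)^{-1},\qquad \#(x\cap tK)\asymp\prod_i\max(1,t/\ell_i).
\end{equation}
If all sides of a box exceed a large multiple of $\lambda_d(x)$, then the number of points of $x$ in it is comparable to its volume.

Write $z=(z^+,z^0,z^-)\in\R^m\times\R^{n_0}\times\R^n$. Let $W=\{z:z^+=0\}$, let $d'=\dim W=d-m$, and let $\hat z$ be the orthogonal projection of $z$ to $W$. For $Z\in(0,\infty)^m$ and $\rho>0$, put $\Pi(Z)=Z_1\cdots Z_m$ and
\[
K(Z,\rho)=\{z:|z_i|\le Z_i\ (i\le m),\ |\hat z|\le\rho\},\qquad K(Z)=K(Z,\min Z).
\]

Let $U<G$ be the group of maps
\[
u(A,A'):z\mapsto(z^++A\hat z,\ z^0+A'z^-,\ z^-),
\]
and write $u_A=u(A,0)$. Lebesgue measure in $(A,A')$ is a Haar measure on $U$. Conjugation by $a_t$ multiplies each matrix entry by a factor $e^{\chi t}$; we call $\chi$ the \emph{exponent} of that entry. All entries of $A$ and $A'$ have positive exponent. For a subgroup $Y\le U$ defined by a set of entries, let $\chi(Y)$ be the sum of their exponents.

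For $g\in G$, let $|g|_t$ be the largest absolute value of an entry of $a_tga_{-t}-I$. The set
\[
B_t(R)=\{u\in U:|u|_t\le R\}
\]
has measure $(2R)^{\dim U}e^{-\chi(U)t}$. The product of two of its elements, and the inverse of one, lie in $B_t(2R+dR^2)$.

Put $\chi_*=\chi_{h+1}$. The numbers $r_1+s_j$, $j\le n$, have sum greater than $1$, so $\chi_*\ge r_1+s_n>r_1$. Similarly $\chi_*>s_1$. Hence every matrix entry with exponent at least $\chi_*$ lies in the upper right $m\times n$ block. Summing over such entries, \eqref{eq:kappa} becomes
\begin{equation}\label{eq:kappa2}
\chi_*\kappa=1-\sum_{\chi\ge\chi_*}(\chi-\chi_*).
\end{equation}
Let $Y_0$ and $Y_1$ be the subgroups given by the entries with $\chi>\chi_*$ and with $\chi\ge\chi_*$, respectively. They are central in $U$, and $\chi(Y_0)<1\le\chi(Y_1)$.

The sets $\D(\alpha)$ are invariant under the flow, since $D(a_tx)=D(x)$. They also respect \emph{duality}. Passing to the dual lattice and exchanging the blocks $z^+$ and $z^-$ is a diffeomorphism of $X_d$ that conjugates the flow with weights $(r,s)$ to the flow with weights $(s,r)$. It identifies the two groups $U$, and $\kappa$ is the same for both flows.

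The next lemma is the recurrence argument of \cite[\S6]{LRSY}, which works for all ordinals.

\begin{lem}\label{lem:escape}
Suppose the action on $X$ is given by a continuous flow, or by iterating a continuous proper map. Then every $x\in\D(\alpha)$ diverges on average.
\end{lem}

\begin{proof}
Otherwise the empirical measures of $x$ have a nonzero vague limit point. It is a finite invariant measure supported in $D(x)$. By Poincar\'e recurrence, some $y\in D(x)$ satisfies $y\in D(y)$. But $y$ has a rank, and all points of $D(y)$ have smaller rank.
\end{proof}

\section{Profiles}

Profiles play the role that templates play in \cite{LRSY}. They record only the lengths of successive excursions.

\begin{defn}
A \emph{profile} is a sequence $\bT=(T_k)_{k\ge0}$ of positive integers with $|T_{k+1}-T_k|\le1$. Put $t_k=T_0+\dots+T_{k-1}$. A lattice $x$ \emph{follows} $\bT$ if there is a constant $C$ such that
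\begin{equation}\label{eq:follow}
e^{-CT_k}\le\lambda_1(a_tx)\le C/T_k\qquad(k\ge0,\ t_k\le t\le t_{k+1}).
\end{equation}
\end{defn}

In the product topology the profiles form a locally compact space, in which each set $\{T_0\le L\}$ is compact and open. The shift $\sigma$ is continuous and proper, so we can speak of the rank of a profile. Adding a positive integer to all terms does not change the rank. The next two proofs adapt the limiting and concatenation arguments of \cite[\S\S2,4]{LRSY}.

\begin{lem}\label{lem:transfer}
If $x$ follows a profile $\bT$ of rank $\alpha$, then $x\in\D(\alpha)$.
\end{lem}

\begin{proof}
We use induction on $\alpha$. The lattice $a_{t_k}x$ follows $\sigma^k\bT$ with the same constant $C$, and \eqref{eq:follow} passes to limits.

Suppose $\sigma^{k_j}\bT\to\bT'$ with $k_j\to\infty$. By Mahler's criterion, a subsequence of $a_{t_{k_j}}x$ converges to a point of $D(x)$ that follows $\bT'$.

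Conversely, suppose $a_{\tau_j}x\to y$, with $\tau_j\in[t_{k_j},t_{k_j+1}]$ and $k_j\to\infty$. By \eqref{eq:follow}, $T_{k_j}$ is bounded. Passing to a subsequence, we get $y=a_ty'$ for some $t\ge0$, where $y'$ follows some $\bT'\in D(\bT)$.

By induction, every point of $D(x)$ has a rank, and the same ranks occur in $D(x)$ and in $D(\bT)$.
\end{proof}

\begin{lem}\label{lem:profiles}
For every countable ordinal $\alpha$ there is a profile of rank $\alpha$. Every such profile satisfies
\begin{equation}\label{eq:slow}
\max_{k\le N}T_k+\sum_{k\le N}\sqrt{T_k}=o(t_N)\qquad(N\to\infty).
\end{equation}
\end{lem}

\begin{proof}
For $\alpha=0$ take $T_k=k+1$. Let $\alpha>0$, and let $(\beta_i)_{i\ge1}$ list the ordinals below $\alpha$, with repetitions allowed. By induction there is a profile $\mathbf S^i$ of rank $\beta_i$ whose terms are all at least $i$. Choose a sequence $(i_p)_{p\ge1}$ taking every positive integer value infinitely often. Let the $p$th \emph{block} consist of the first $p$ terms of $\mathbf S^{i_p}$. Form $\bT$ by joining the $p$th block to the next one by at least $p$ steps $+1$ followed by at least $p$ steps $-1$. Then $\mathbf S^i\in D(\bT)$ for all $i$.

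Suppose $\sigma^{k_j}\bT\to\bT'$ with $k_j\to\infty$. Since $T_{k_j}$ is bounded, $k_j$ lies within bounded distance of a block whose index $i_p$ is bounded. Along a subsequence, $i_p=i$ is constant and one of the following holds.
\begin{itemize}
\item The distance from $k_j$ to the right end of the block is bounded. Then $\bT'$ is eventually increasing and has rank $0$.
\item The distance to the left end is bounded. Then $\bT'$ shares a tail with $\mathbf S^i$ and has rank $\beta_i$.
\item Both distances tend to infinity. Then $\bT'\in D(\mathbf S^i)$.
\end{itemize}
In each case $\bT'$ has rank less than $\alpha$. Hence $\bT$ has rank $\alpha$.

For any profile of rank $\alpha$, Lemma \ref{lem:escape} gives $N=o(t_N)$. The bound on increments gives $\max_{k\le N}T_k\le T_0+\sqrt{2t_N}$. Now \eqref{eq:slow} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Existence of lattices with a given profile}\label{sec:existence}

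In this section and the next we assume, by duality, that $m\le n$. Thus $d'\ge d/2$ and $d'\ge2$. Throughout, $T$ is a sufficiently large integer, and $E$ stands for a quantity $e^{O(\sqrt T)}$ that may change from line to line. Put
\[
\cN(z)=\prod_{i\le m}\max(|z_i|,|\hat z|),\qquad H=e^{(d+r_m/2)T},\qquad \epsilon=T^{-d-2},\qquad \tau=e^{-\sqrt T/(2m)}.
\]
Let $\cZ$ be the set of $Z\in(e^{\Z})^m$ with $\Pi(Z)=1$ and $\max Z\le H$. It has $O(T^{m-1})$ elements, and
\begin{equation}\label{eq:boxes}
\cN(z)\le1,\ |z|\le H\quad\Longrightarrow\quad z\in eK(Z)\text{ for some }Z\in\cZ.
\end{equation}
To see this, round the factors of $\cN(z)$ down to powers of $e$, replacing zeros by very small powers. Then increase those below $1$ until the product is $1$.

For $Y\in\{Y_0,Y_1\}$, the entries of $Y$ in row $i$ occupy the first $n_i\ge0$ columns of the upper right block. Define $Z^Y=Z^Y(T)$ by
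\[
Z^Y_i=\exp\big(((n_i-1)r_i+s_1+\dots+s_{n_i})T\big).
\]
Then $e^{-r_iT}\le Z_i^Y\le e^{(d-1)T}$ and $\Pi(Z^Y)=e^{(\chi(Y)-1)T}$.

\subsection{Marked lattices}
Fix small closed coordinate cubes $\Omega_k\subset W$, indexed by $k\in\Z/n\Z$, with the following two properties. Their points have norm at most $1/2$ and positive coordinates in $W$. For every choice of $q_k\in\Omega_k$, all minors of the $n\times n$ matrix with rows $q_k^-$ are nonzero. By compactness, these minors are bounded away from zero.

\begin{defn}\label{def:marked}
A \emph{$(T,k)$-marking} of $x\in X_d$ is a primitive vector $v\in x$ such that
\begin{enumerate}
\item[(a)] $v\in\R_{>0}\Omega_k$ and $e^{-\sqrt T}\le|v|\le1/T$;
\item[(b)] $\cN(z^\perp)\ge e^{-\sqrt T}$ for all $z\in x\smallsetminus\R v$ with $|z^\perp|\le e^{dT}$.
\end{enumerate}
Here $z^\perp$ is the orthogonal projection of $z$ to $v^\perp$.
\end{defn}

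A marked lattice has $\lambda_1(x)\ge e^{-\sqrt T}$, and hence $\lambda_d(x)\ll e^{(d-1)\sqrt T}$.

\begin{lem}\label{lem:start}
For each large $T$ there is a nonempty open set $\mathcal O\subset X_d$ such that the $U$-orbit of every $x\in\mathcal O$ contains a lattice with a $(T,0)$-marking.
\end{lem}

\begin{proof}
Let $v$ be the centre of $T^{-1}\Omega_0$. The set
\[
\{z\in v^\perp:|z|\le2e^{dT},\ \cN(z)\le2e^{-\sqrt T}\}
\]
has volume $O(T^{m}e^{-\sqrt T})$. By the Minkowski--Hlawka theorem, some lattice $\Lambda\subset v^\perp$ of covolume $1/|v|$ has no nonzero point in this set. Then $v$ marks $\Z v\oplus\Lambda$, with room to spare in each condition. If $g\in G$ is close to $I$, there is $u\in U$ close to $I$ with $ugv\in W$. Condition (b) involves only finitely many points $z^\perp$, so $ugv$ marks $ug(\Z v\oplus\Lambda)$.
\end{proof}

\begin{lem}\label{lem:count}
Let $v$ be a $(T,k)$-marking of $x$, and let $0<\varrho\le Z_i\le e^{dT}/d$ for all $i$. Then the projected lattice $x^\perp$ has at most $E\max(1,\varrho)^d\,\Pi(Z)$ nonzero points in $K(Z,\varrho)$.
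\end{lem}

\begin{proof}
If $\Pi(Z)<e^{-\sqrt T}$, there are no such points. Otherwise put $\varrho'=\min(1,\varrho)$, and choose $Z'$ with $\varrho'\le Z_i'\le Z_i$ and $\Pi(Z')=\min(1,\Pi(Z))$. By Definition \ref{def:marked}(b), each translate of $\frac13e^{-\sqrt T}K(Z',\varrho')$ contains at most one point of $x^\perp$. At most $E\max(1,\varrho)^d\Pi(Z)$ translates are needed to cover $K(Z,\varrho)$.
\end{proof}

\subsection{A random excursion}
Let $v$ be a $(T,k)$-marking of $x$, and put $\delta_i=e^{-r_iT}/T$. Let $S$ be the set of $u(A,A')$ such that the entries of $A'$ lie in $[-1,1]$ and each row $A_i$, viewed as a functional on $W$, satisfies
\[
A_iv\in[\delta_i/2,\delta_i],\qquad \|A_i|_{W\cap v^\perp}\|\le1.
\]
Then $S\subset B_0(2)$, and $S$ has measure $\gg e^{-T}$. For $u\in S$,
\begin{equation}\label{eq:exit}
|a_Tuv|\ll1/T,\qquad (a_Tuv)_i\ge1/(2T)\quad(i\le m).
\end{equation}
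In the rest of this section, $u$ is uniformly distributed in $S$.

\begin{lem}\label{lem:moment}
\begin{enumerate}
\item[(i)] If $H^{-m}\le Z_i\le H$ and $e^{-\sqrt T}\le\rho\le1$, then
\[
\EE\,\#\{z\in x\smallsetminus\R v:a_Tuz\in K(Z,\rho)\}\ll T^2\rho^{d'}\Pi(Z).
\]
\item[(ii)] For $Y\in\{Y_0,Y_1\}$, we have $\EE\,\#(ux\cap K(Z^Y,1))\le E\max(1,\Pi(Z^Y))$.
\item[(iii)] If $m=1$ and $\mathcal D=\{z:|z_1|\le1,\ \hat z\in T^{-1}\Omega_{k+1}\}$, then
\[
\EE\,\#(a_Tux\cap\mathcal D)\gg T^{1-d}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $\zeta_i=e^{-r_iT}Z_i$, so that $\Pi(\zeta)=e^{-T}\Pi(Z)$. The event $a_Tuz\in K(Z,\rho)$ implies
\begin{equation}\label{eq:event}
|z_i+A_i\hat z|\le\zeta_i,\qquad |z^0+A'z^-|\le\rho,\qquad |z_j^-|\le\rho e^{s_jT}.
\end{equation}
We consider only those $z$ for which \eqref{eq:event} is possible. They satisfy $|\hat z|\ll e^T$.

Write $z=z^\perp+\beta v$ and put $\zeta_0=\min(1,\zeta_1,\dots,\zeta_m)$. Let $\varrho$ and $\gamma$ be obtained by rounding $\max(|\hat z-\beta v|,\zeta_0)$ and $\max(|\beta|,\zeta_0)$ up to powers of $2$. This sorts the vectors $z$ into $O(T^2)$ classes, with $\gamma\le Ee^T$. For a given class put
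\[
Z_i'=\max(\zeta_i,\varrho,\gamma\delta_i).
\]
The first condition in \eqref{eq:event} forces $|z_i|\le3Z_i'$. The density of $A_i\hat z$ is $\ll1/\max(|\hat z-\beta v|,|\beta|\delta_i)$. The second condition forces $|\hat z|\ll\rho+|z^-|$. Since the rows of $A$ and $A'$ are independent, the probability of \eqref{eq:event} is
\begin{equation}\label{eq:prob}
\ll\frac{\Pi(\zeta)}{\Pi(Z')}\min\Big(1,\frac\rho{|\hat z|}\Big)^{n_0}.
\end{equation}

Suppose $\varrho\ge e^{d\sqrt T}$. On this class $|\hat z|\asymp R:=\max(\varrho,\gamma|v|)$. The class lies in a box with half-sides $3Z_i'$, $O(R)$ and $\rho e^{s_jT}$ in the three blocks. All these sides are much larger than $\lambda_d(x)$, so the class has $\ll\Pi(Z')R^{n_0}\rho^ne^T$ elements. By \eqref{eq:prob}, it contributes $\ll\rho^{d'}\Pi(Z)$.

Suppose $\varrho<e^{d\sqrt T}$. Then $3Z_i'\le e^{dT}/d$, so by Lemma \ref{lem:count} the class has at most $E(1+\gamma)\Pi(Z')$ elements. If $n_0\ge1$, the last factor in \eqref{eq:prob} is at most $E/(1+\gamma)$. If $n_0=0$, then $n\ge2$ and $s_n\le1/2$, and the bound on $z_n^-$ gives $\gamma\le Ee^{T/2}$. In either case the class contributes at most $Ee^{-T/2}\Pi(Z)\le\rho^{d'}\Pi(Z)$.

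(ii) Use the same classes with $\zeta=Z^Y$. Now $|\hat z|\ll1$, so $\varrho\ll1$ and $\gamma\le E$. By Lemma \ref{lem:count}, each class contributes at most $E\,\Pi(Z^Y)$. The multiples of $v$ contribute at most $E$.

(iii) Put $R=e^{s_1T}/T$ and let $c>0$ be a small constant. Consider the vectors $z\in x$ such that $(a_Tz)^-$ lies in the projection of $T^{-1}\Omega_{k+1}$ and all coordinates of $z^+$ and $z^0$ lie in $[-cR,cR]$. There are $\gg e^TT^{-n}R^{1+n_0}$ of them.

For each such $z$, both $|z^-|$ and the distance from $\hat z$ to $\R v$ are $\asymp R$. If $n\ge2$, this follows from
\[
|z_1^-v_2^--z_2^-v_1^-|\gg R|v|,
\]
which is clear when $s_1>s_2$ and comes from the choice of the cubes when $s_1=s_2$. If $n=1$, then $n_0\ge1$, and it follows because $z^0$ is small compared with $z^-$, whereas $|v^0|\asymp|v^-|$.

Consequently the density of $((uz)^+,(uz)^0)$ is $\gg R^{-1-n_0}$ on the unit ball. Hence $\PP(a_Tuz\in\mathcal D)\gg e^{-T}T^{-n_0}R^{-1-n_0}$. Summing over $z$ proves (iii).
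\end{proof}

\subsection{Selecting the next vector}
Lemma \ref{lem:moment} gives a lower bound for $\cN$ on the lattice at the end of an excursion. To continue, we need such a bound modulo the next short vector. This is where the inequality $d'\ge d/2$ is used.

\begin{lem}\label{lem:select}
Suppose $y\in X_d$ satisfies
\begin{equation}\label{eq:S}
y\cap\epsilon K(Z)=\{0\}\qquad\text{for all }Z\in\cZ.
\end{equation}
Let $w_1,\dots,w_d$ be a basis of $y$ and let $w_0\in y$, all of length at most $T^C$. If $T$ is large in terms of $C$, then some vector $v=w_0+\sum k_iw_i$, with integers $1\le k_i\le T^{2d}$, satisfies
\begin{equation}\label{eq:good}
\cN(z-\beta v)>\tau^m\quad\text{whenever }z\in y\smallsetminus\R v,\ \beta\in\R,\ |z-\beta v|\le\tau H.
\end{equation}
\end{lem}

\begin{proof}
In this proof, constants may depend on $C$. Put $Q=T^d$. For $Z\in\cZ$ and $\ell>0$, let $\Sigma_Z(\ell)$ be the span of $y\cap\ell K(Z)$. Only $O(T^{m-1})$ proper subspaces $\Sigma$ arise in this way, and each is spanned by vectors of $y$ of length $e^{O(T)}$. For each of them fix a unit functional $\xi_\Sigma$ vanishing on $\Sigma$. When $\dim\Sigma<d'$, choose it to depend only on $\hat z$.

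We first find $v$ such that, for all these $\Sigma$:
\begin{enumerate}
\item $|\xi_\Sigma(v)|\ge T^{-O(1)}$;
\item if $\dim\Sigma\le d-2$, the image of $v$ in $y/(y\cap\Sigma)$ is not divisible by any integer $a\ge Q$.
\end{enumerate}
Choose $k_1,\dots,k_d$ independently and uniformly in $\{1,\dots,Q^2\}$. It suffices to show that each condition fails with probability $O(1/Q)$ for each $\Sigma$.

Since the $w_i$ have determinant $\pm1$, some $|\xi_\Sigma(w_i)|$ with $i\ge1$ is at least $T^{-O(1)}$. Given the other coefficients, at most one value of $k_i$ makes $|\xi_\Sigma(v)|<|\xi_\Sigma(w_i)|/2$. This deals with (1).

For (2) we use a simple case of Ekedahl's sieve \cite{Ek}. There is a surjective homomorphism $(f,g):y\to\Z^2$ that vanishes on $y\cap\Sigma$ and has size $e^{O(T)}$ on the $w_i$. An integer $a\le Q^2$ divides both $f(v)$ and $g(v)$ with probability $O(a^{-2})$. So a common divisor in $[Q,Q^2]$ occurs with probability $O(1/Q)$. If there is a common divisor $a\ge Q$ but none in this interval, then there is a common prime divisor $p>Q^2$.

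To bound the probability of this last event, assume without loss of generality that $f(w_1)\ne0$. Each of the $O(T)$ primes $p>Q^2$ dividing $f(w_1)$ divides $f(v)$ with probability at most $Q^{-2}$, because $f$ is onto. Every common prime divisor also divides
\[
f(w_1)g(v)-g(w_1)f(v).
\]
This is a nonconstant affine function of $k_2,\dots,k_d$ alone. It vanishes with probability at most $Q^{-2}$, and otherwise has $O(T)$ prime factors. Each such factor $p>Q^2$ not dividing $f(w_1)$ divides $f(v)$ for at most one value of $k_1$. The total probability is $O(T/Q^2)$, as required.

Now fix $v$ satisfying (1) and (2), and suppose \eqref{eq:good} fails. By \eqref{eq:boxes}, there are $z\in y\smallsetminus\R v$, $\beta\in\R$ and $Z\in\cZ$ with $z_0:=z-\beta v\in e\tau K(Z)$. Let $\|\cdot\|$ be the norm with unit ball $K(Z)$, and let $\rho=\min Z\le1$. Then $\|v\|\le T^{O(1)}/\rho$. The successive minima $\ell\le\ell'$ of $\Z v+\Z z$ in this norm satisfy
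\begin{equation}\label{eq:plane}
\ell\ge\epsilon,\qquad \ell\ell'\ll\|v\|\,\|z_0\|\le T^{O(1)}\tau/\rho.
\end{equation}
Put $\Sigma=\Sigma_Z(\ell)$ and $l=\dim\Sigma$. Since $v\in\Sigma_Z(\ell')$, condition (1) gives $\Sigma_Z(\ell')=\R^d$. As $\vol K(Z)\asymp\rho^{d'}$, we obtain from \eqref{eq:mink} that
\[
\rho^{-d/2}\le\rho^{-d'}\ll\ell^{\,l}(\ell')^{d-l}.
\]
If $l\ge d/2$, the right side is at most $(\ell\ell')^{d/2}$. This contradicts \eqref{eq:plane}, because $\tau$ decays faster than any power of $T$.

Therefore $l<d/2$. In particular $l\le d-2$ and $l<d'$, so $\xi_\Sigma$ factors through the projection to $W$. Choose $w=az+bv$ with $\|w\|=\ell$. Then $\gcd(a,b)=1$ and $w\in\Sigma$. Write $w=az_0+\beta'v$. From $\xi_\Sigma(w)=0$, $|\hat z_0|\le e\tau\rho$ and (1), we get $|\beta'|\le T^{O(1)}|a|\tau\rho$. Hence
\[
\epsilon\le\|w\|\le T^{O(1)}|a|\tau,
\]
which forces $|a|>Q$. But $az+bv\in\Sigma$ and $\gcd(a,b)=1$, so $a$ divides the image of $v$ in $y/(y\cap\Sigma)$. This contradicts (2).
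\end{proof}

\subsection{The inductive construction}
We write $c^+=\max(c,0)$ for real $c$.

\begin{prop}\label{prop:step}
There is $T_*$ with the following property. Let $T\ge T_*$, let $|T'-T|\le1$, and let $v$ be a $(T,k)$-marking of $x$. Then there is a finite set $\mathcal U\subset B_0(3)$ such that:
\begin{enumerate}
\item[(a)] $T^{-O(1)}e^{(\chi(U)-1)T}\le\#\mathcal U\le e^{O(T)}$, and $|u'u^{-1}|_T\ge T$ for distinct $u,u'\in\mathcal U$;
\item[(b)] for $u\in\mathcal U$, the lattice $a_Tux$ has a $(T',k+1)$-marking, and $|a_Tuv|\ll1/T$;
\item[(c)] for $u\in\mathcal U$ and $Y\in\{Y_0,Y_1\}$, we have $\#(ux\cap K(Z^Y,1))\le Ee^{(\chi(Y)-1)^+T}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $y=a_Tux$ for random $u\in S$. We claim that, with probability at least $T^{-O(1)}$, the lattice $y$ satisfies \eqref{eq:S} and contains a vector $v'$ such that
\begin{equation}\label{eq:next}
|v'|\le T^{O(1)},\qquad \hat v'\in T^{-1}\Omega_{k+1},\qquad v'\text{ satisfies \eqref{eq:good}}.
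\end{equation}
Note that \eqref{eq:S} implies $\lambda_1(y)\ge\epsilon$. By \eqref{eq:exit}, no nonzero multiple of $a_Tuv$ violates \eqref{eq:S}.

\emph{The case $m\ge2$.} By Lemma \ref{lem:moment}(i), condition \eqref{eq:S} fails with probability $O(T^{m+1}\epsilon^m)=o(1)$. Put $\rho=T^{-2d-5}$ and
\[
K'=K\big((T^{-3}\rho^{1-d},\rho,\dots,\rho),\rho\big),\qquad\text{so that }\vol K'\asymp T^{-3}.
\]
By Lemma \ref{lem:moment}(i), and by \eqref{eq:exit} with $i=2$, we have $y\cap K'=\{0\}$ with probability $1-O(1/T)$. In that case \eqref{eq:mink} gives a basis $w_1,\dots,w_d$ of $y$ in $O(T^3)K'$, and so $|\hat w_i|\ll T^{-2d-2}$. Choose $w_0\in y$ differing from the centre of $T^{-1}\Omega_{k+1}$ by an element of $O(T^3)K'$. Every vector considered in Lemma \ref{lem:select} then projects to within $O(T^{-2})$ of that centre. So the lemma gives \eqref{eq:next}.

\emph{The case $m=1$.} Here $\cZ=\{1\}$. Put $K=K(1)$, which contains $\mathcal D$. Since $\lambda_d(y)\gg1$, \eqref{eq:mink} gives
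\[
\#(y\cap\mathcal D)\ll\epsilon^{1-d}\,\#(y\cap\epsilon K).
\]
By Lemma \ref{lem:moment}(i), the lattices violating \eqref{eq:S} therefore contribute $O(T^2\epsilon)=O(T^{-d})$ to the expectation in Lemma \ref{lem:moment}(iii). Each of the other lattices has $O(\epsilon^{1-d})$ points in $\mathcal D$. So, with probability at least $T^{-O(1)}$, condition \eqref{eq:S} holds and there is $v'\in y\cap\mathcal D$. For $z\in y\smallsetminus\R v'$ we have $\cN(z-\beta v')\gg|z\wedge v'|/|v'|\gg\epsilon^2$, so \eqref{eq:good} holds as well. This proves the claim.

By Lemma \ref{lem:moment}(ii) and Markov's inequality, the bounds in (c) hold for $u$ outside a set of probability $2e^{-\sqrt T}$. Hence the set $S'\subset S$ on which all the above properties hold has Haar measure at least $T^{-O(1)}e^{-T}$.

For $u\in S'$, define $b\in U$ by
\[
bz=z-\frac{z_1^-}{(v')_1^-}\big((v')^+,0,0\big).
\]
Then $|b|_0\le T^{O(1)}$ and $bv'=\hat v'$. The maps $b^{\pm1}$ change $|\cdot|$ and $\cN$ by factors at most $T^{O(1)}$. Moreover,
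\[
T^{O(1)}e^{dT'}\le\tau H,\qquad T^{-O(1)}\tau^m\ge e^{-\sqrt{T'}},\qquad\lambda_1(by)\ge T^{-O(1)}.
\]
It follows from \eqref{eq:next} that the primitive vector of $by$ on the ray through $bv'$ is a $(T',k+1)$-marking.

Put $\tilde u=a_{-T}ba_Tu$. Then $\tilde u\in B_0(3)$ and $a_T\tilde ux=by$. The map $b$ moves $a_Tuv$ by at most $T^{O(1)}e^{-s_1T}$, so $\tilde u$ satisfies (b). The map $a_{-T}b^{-1}a_T$ sends $K(Z^Y,1)$ into $2K(Z^Y,1)$, so $\tilde u$ satisfies (c) by \eqref{eq:mink}.

Let $\mathcal U$ be a maximal subset of $\{\tilde u:u\in S'\}$ with the separation property in (a). The sets $B_T(T^{O(1)})u$, $u\in\mathcal U$, cover $S'$. Comparing measures gives the lower bound on $\#\mathcal U$, and separation gives the upper bound.
\end{proof}

Now let $\bT$ be a profile with all terms at least $T_*$, enlarging $T_*$ when necessary. Let $v_0$ be a $(T_0,0)$-marking of a lattice $x_0$. Repeated use of Proposition \ref{prop:step} produces a tree. A node of level $k$ carries a lattice $x_k$ with a $(T_k,k)$-marking $v_k$. Its children correspond to the elements $u_k$ of the associated set $\mathcal U$, and carry the lattices $x_{k+1}=a_{T_k}u_kx_k$.

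For an infinite branch $\omega=(u_0,u_1,\dots)$, define the convergent products
\[
u^{(k)}=\cdots(a_{t_k-t_{k+2}}u_{k+2}a_{t_{k+2}-t_k})(a_{-T_k}u_{k+1}a_{T_k})u_k\in B_0(4).
\]
Put $u_\omega=u^{(0)}$ and $g_k=a_{t_k}u_\omega$. Then $g_kx_0=u^{(k)}x_k$. Define $p_k=p_k(\omega)\in x_0$ by $g_kp_k=u^{(k)}v_k$; it depends only on the node of level $k$. By Proposition \ref{prop:step}(b),
\begin{equation}\label{eq:pk}
(g_kp_k)^-=v_k^-,\qquad |g_kp_k|\ll1/T_k,\qquad |g_{k+1}p_k|\ll1/T_k.
\end{equation}
The separation in Proposition \ref{prop:step}(a) gives
\begin{equation}\label{eq:sep}
|u_{\omega'}u_\omega^{-1}|_{t_N}\ge1\quad\text{if $\omega$ and $\omega'$ pass through different nodes of level $N$}.
\end{equation}

\begin{cor}\label{cor:follow}
For every branch $\omega$, the lattice $u_\omega x_0$ follows $\bT$.
\end{cor}

\begin{proof}
The upper bound in \eqref{eq:follow} follows from \eqref{eq:pk} and the convexity of $t\mapsto|a_tz|$. The lower bound follows from $\lambda_1(x_k)\ge e^{-\sqrt{T_k}}$.
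\end{proof}

\section{Counting branches and a lower bound on dimension}

Keep the tree just constructed, and assume that $\bT$ satisfies \eqref{eq:slow}. Choose a random branch by giving equal probability to the children of each node, and let $\mu$ be the law of $u_\omega$. By Proposition \ref{prop:step}(a), each node of level $N$ has probability at most
\begin{equation}\label{eq:mass}
\exp\big(-(\chi(U)-1)t_N+o(t_N)\big).
\end{equation}
We say that a subset of $U$ \emph{meets} a node if it contains $u_\omega$ for some branch $\omega$ through that node.

\begin{lem}\label{lem:tube}
Fix $C\ge1$, and let $Y\in\{Y_0,Y_1\}$, $u\in U$ and $k_0\le N$. Among the level-$N$ descendants of a given node of level $k_0$, the set $YB_{t_N}(C)u$ meets at most
\[
\exp\big((\chi(Y)-1)^+(t_N-t_{k_0})+o(t_N)\big).
\]
The error term is uniform in $u$, $k_0$ and the node.
\end{lem}

\begin{proof}
If $N<k_0+n$, this follows from Proposition \ref{prop:step}(a) and \eqref{eq:slow}. Assume $N\ge k_0+n$. Consider only branches $\omega$ through the given node with $u_\omega\in YB_{t_N}(C)u$. We count the possible sequences $(p_k)$.

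Let $\omega,\omega'$ be two such branches, and use primes for objects attached to $\omega'$. Since $Y$ is central, for $k\le N$ we can write
\[
g_k'=(I+M_k)b_kg_k,\qquad M_k=a_{t_k}M_0a_{-t_k},\qquad I+M_0\in Y,\qquad |b_k|_{t_N-t_k}\ll1.
\]
Let $k_0+n\le k\le N$, put $T=T_k$, and suppose that $p_{k-l}'=p_{k-l}$ for $1\le l\le n$. We claim that
\begin{equation}\label{eq:rows}
\text{the entries in row $i$ of $M_k$ have absolute value at most $EZ_i^Y(T)$.}
\end{equation}

Apply \eqref{eq:pk} to both branches at time $t_{k-l+1}$. As $M_{k-l+1}z$ depends only on $z^-$, we get $|M_{k-l+1}g_{k-l+1}p_{k-l}|\ll1$. Since $t_k-t_{k-l}=lT+O(1)$, flowing to time $t_k$ gives
\[
|(M_kg_kp_{k-l})_i|\ll e^{(l-1)r_iT}.
\]
We may assume $n_i\ge1$. Choose $q_l\in\Omega_{k-l}$ proportional to $v_{k-l}$. The vector $\xi\in\R^{n_i}$ formed by row $i$ of $M_k$ then satisfies
\[
|P\xi|\le Ee^{(n_i-1)r_iT},\qquad P=\big(e^{-s_j(t_k-t_{k-l})}(q_l^-)_j\big)_{1\le l,j\le n_i}.
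\]
In the expansion of $\det P$, the largest exponential factor belongs exactly to the permutations preserving each group of equal $s_j$. All other factors are exponentially smaller in $T$. The coefficient of the largest factor is a product of minors of the matrix $(q_l^-)$, so it is bounded away from zero. Hence
\[
|\det P|\gg\exp\Big(-T\sum_{j\le n_i}js_j\Big).
\]
By the rearrangement inequality, every cofactor of $P$ is $\ll\exp(-T\sum_{j\le n_i}(j-1)s_j)$. Cramer's rule now gives \eqref{eq:rows}.

Suppose $k<N$, and put $K=K(Z^Y,1)$. By \eqref{eq:pk}, $g_k'p_k'\in O(1)K$. By \eqref{eq:rows}, $I-M_k$ maps $K$ into $EK$. Every $b\in U$ with $|b|_T\ll1$ maps $K$ into $O(1)K$, because $Z_i^Y\ge e^{-r_iT}$. Therefore
\[
g_kp_k'=b_k^{-1}(I-M_k)g_k'p_k'\in g_kx_0\cap EK.
\]
Also $g_kx_0=bu_kx_k$ with $|b|_T\le4$. Keeping $\omega$ fixed, Proposition \ref{prop:step}(c) and \eqref{eq:mink} show that $p_k'$ takes at most $Ee^{(\chi(Y)-1)^+T_k}$ values.

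There are $e^{O(T_{k_0})}$ choices for $p_{k_0},\dots,p_{k_0+n-1}$. Multiplying the bounds and using \eqref{eq:slow}, we find that the number of sequences $(p_{k_0},\dots,p_{N-1})$ obeys the bound in the statement. If two branches have the same sequence, then \eqref{eq:rows} with $k=N$ gives $|u_{\omega'}u_\omega^{-1}|_{t_N}\le e^{O(T_N)}$. By \eqref{eq:sep}, each sequence thus accounts for at most $e^{O(T_N)}=e^{o(t_N)}$ nodes of level $N$.
\end{proof}

\begin{prop}\label{prop:frostman}
The set of all $u_\omega$ has Hausdorff dimension at least $\dim U-\kappa$.
\end{prop}

\begin{proof}
Let $\mathcal B=B_0(e^{-L})u$, with $L$ large. Let $\chi_{\min}$ be the least exponent of $U$. Choose $k$ maximal with $t_k\le L/\chi_*$, and $N$ minimal with $t_N\ge L/\chi_{\min}$. By \eqref{eq:slow}, $t_k=L/\chi_*+o(L)$ and $t_N\ll L$.

We have $\mathcal B\subset Y_0B_{t_k}(1)u$ and $\chi(Y_0)<1$. So by Lemma \ref{lem:tube}, $\mathcal B$ meets $e^{o(L)}$ nodes of level $k$.

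Next, $B_{t_N}(1)\subset B_0(e^{-L})$. A volume comparison in $U/Y_1$ shows that $\mathcal B$ is covered by
\[
O\Big(\prod_{\chi<\chi_*}e^{\chi t_N-L}\Big)
\]
right translates of $Y_1B_{t_N}(O(1))$, where the product is over entries of $U$. Apply Lemma \ref{lem:tube} to each translate and to each node of level $k$ that $\mathcal B$ meets. Together with \eqref{eq:mass}, this gives
\begin{align*}
\log\mu(\mathcal B)&\le\sum_{\chi<\chi_*}(\chi t_N-L)+(\chi(Y_1)-1)(t_N-t_k)-(\chi(U)-1)t_N+o(L)\\
&=-\Big(\dim U-\dim Y_1+\frac{\chi(Y_1)-1}{\chi_*}\Big)L+o(L).
\end{align*}
By \eqref{eq:kappa2}, the expression in parentheses is $\dim U-\kappa$. The mass distribution principle completes the proof.
\end{proof}

\begin{cor}\label{cor:lower}
For every countable ordinal $\alpha$, we have $\dim_H\D(\alpha)\ge\dim X_d-\kappa$. If $n_0=0$, then $\dim_H\{A:u_Ax\in\D(\alpha)\}\ge mn-\kappa$ for every $x\in X_d$.
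\end{cor}

\begin{proof}
By Lemma \ref{lem:profiles}, choose a profile of rank $\alpha$ all of whose terms are large. Let $\mathcal O$ be given by Lemma \ref{lem:start} with $T=T_0$. By Lemma \ref{lem:transfer}, Corollary \ref{cor:follow} and Proposition \ref{prop:frostman},
\begin{equation}\label{eq:leaf}
\dim_H\{u\in U:ux\in\D(\alpha)\}\ge\dim U-\kappa\qquad(x\in\mathcal O).
\end{equation}
Choose a small submanifold $P\subset\mathcal O$ transverse to the $U$-orbits and of complementary dimension. The map $U\times P\to X_d$, $(u,p)\mapsto up$, is a local diffeomorphism. Marstrand's slicing inequality \cite[Chapter 7]{F} says that a subset of $U\times P$ whose fibres over $P$ all have dimension at least $c$ has dimension at least $c+\dim P$. This proves the first assertion.

Let $n_0=0$. By \cite[Theorem 2.2]{KW}, for every $x\in X_d$ the image of normalized Lebesgue measure on a ball under $A\mapsto a_tu_Ax$ converges to the Haar probability measure as $t\to\infty$. So $a_tu_Ax\in\mathcal O$ for some $t$ and $A$. Since $a_t$ normalizes $U$ and preserves $\D(\alpha)$, the bound \eqref{eq:leaf} holds for $x$ as well.
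\end{proof}

\section{Escape of mass and an upper bound on dimension}

We no longer assume $m\le n$. Here $T$ is a large integer, and $u=u(A,A')$ is uniformly distributed in $B_0(1)$. The estimates hold equally, with other constants, for any fixed box $B_0(R)$. Hence they can also be applied to the dual flow.

For $\Delta\in\bigwedge^l\R^d$, let $\|\Delta\|$ be the Euclidean norm. Let $\|\Delta\|_{Z,\rho}$ be the norm of the image of $\Delta$ under $\diag(Z_1^{-1},\dots,Z_m^{-1},\rho^{-1},\dots,\rho^{-1})$. It is nonincreasing in each parameter. Put $\|\Delta\|_Z=\|\Delta\|_{Z,\min Z}$ and $\cZ_-=\{1,e^{-1},e^{-2},\dots\}^m$.

\subsection{Estimates in exterior powers}

\begin{lem}\label{lem:low}
Let $1\le l\le m$, let $\Delta\in\bigwedge^l\R^d$ be nonzero and decomposable, and let $Z\in\cZ_-$ satisfy $\min Z\le e^{-2T}$. Then
\[
\frac{\PP(\|a_Tu\Delta\|_Z\le1)}{\Pi(Z)}\le T^{O(1)}e^{-T}\sum_{Z'}\frac{\mathbf 1[\|\Delta\|_{Z'}\le1]}{\Pi(Z')},
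\]
where the sum is over $Z'\in\cZ_-$ with $|\log(Z_i'/Z_i)|\ll T$ for all $i$.
\end{lem}

\begin{proof}
Let $\psi(y)=y^{-1}\mathbf 1[y\le1]$. We first integrate over one row of $A$. Write $u_{A_i}$ for the matrix obtained from $u_A$ by deleting the other rows of $A$. We claim that, for all $\zeta\in(0,\infty)^m$ and $\varrho>0$,
\begin{equation}\label{eq:row}
\EE\,\psi(\|u_{A_i}\Delta\|_{\zeta,\varrho})\ll\sum_R\frac{\zeta_i}{R}\Big(1+\log\frac R{\zeta_i}\Big)\psi\big(c\|\Delta\|_{\zeta',\min(\varrho,R)}\big).
\end{equation}
Here $c>0$ is a constant, $R$ ranges over the elements of $\zeta_ie^{\Z_{\ge0}}$ not exceeding $e\max(\zeta_i,\varrho)$, and $\zeta'$ is $\zeta$ with $\zeta_i$ replaced by $R$.

Write $\Delta$ as the wedge of the columns of a $d\times l$ matrix with rows $f_1,\dots,f_d\in\R^l$. The norm $\|\Delta\|_{\zeta,\varrho}$ is comparable to the volume of the convex hull of the points $\pm f_j/\zeta_j$ for $j\le m$ and $\pm f_j/\varrho$ for $j>m$. Let $Q$ be this hull with $j=i$ omitted. By approximating $\Delta$ and adjusting $c$, we may assume that $Q$ has interior. Let $\|\cdot\|_Q$ be the associated norm. Adjoining $\pm f$ to $Q$ multiplies its volume by a factor $\asymp\max(1,\|f\|_Q)$.

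Let $R$ be the least element of $\zeta_ie^{\Z_{\ge0}}$ with $\|f_j\|_Q\le R$ for all $j>m$. It lies in the stated range. Put $V=\|f_i+\sum_{j>m}A_{ij}f_j\|_Q$, where the columns of $A$ are indexed by $j>m$. For every value of $A_i$,
\[
\|u_{A_i}\Delta\|_{\zeta,\varrho}\asymp\vol(Q)\max(1,V/\zeta_i),\qquad
\|\Delta\|_{\zeta',\min(\varrho,R)}\asymp\vol(Q)\max(1,V/R).
\]
The ratio of the two right sides is $\min(R,\max(\zeta_i,V))/\zeta_i$, which is at least $1$. If $R>\zeta_i$, then $\|f_j\|_Q>R/e$ for some $j>m$, and so $\PP(V\le t)\ll t/R$ for $t>0$. In all cases, the reciprocal of the ratio therefore has expectation $\ll(\zeta_i/R)(1+\log(R/\zeta_i))$. This proves \eqref{eq:row}.

Now put $\zeta_i=e^{-r_iT}Z_i$ and $\varrho=e^{s_1T}\min Z$. Since $u=u(0,A')u_A$ and $A'$ is bounded, $\|a_Tu\Delta\|_Z\gg\|u_A\Delta\|_{\zeta,\varrho}$. The matrices $u_{A_i}$ commute, so we may apply \eqref{eq:row} to each row in turn. Each sum has $O(T)$ terms. Unless the probability in question is zero, we obtain $\zeta'$ with $\zeta_i\le\zeta_i'\le e\max(\zeta_i,\varrho)$ such that
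\[
y:=\|\Delta\|_{\zeta'}\ll1,\qquad \PP(\|a_Tu\Delta\|_Z\le1)\ll T^{2m}\,\frac{e^{-T}\Pi(Z)}{y\,\Pi(\zeta')}.
\]
If $\|\Delta\|_{e^{-T}Z}\le1$, the term $Z'=e^{-T}Z$ already proves the lemma. Otherwise $y\ge e^{-O(T)}$. In that case let $Z'$ be obtained by rounding the coordinates of $y^{1/l}\zeta'$ up to powers of $e$. Then $\|\Delta\|_{Z'}\le1$ and $|\log(Z_i'/Z_i)|\ll T$. Since $l\le m$,
\[
\Pi(Z')\ll y^{m/l}\Pi(\zeta')\ll y\,\Pi(\zeta').
\]
Finally $Z_i'\ll\max(e^{-r_iT},e^{-T})$, so $Z'\in\cZ_-$.
\end{proof}

The next lemma is needed only when the flow has zero weights.

\begin{lem}\label{lem:middle}
If $m<l<d-n$ and $0\ne\Delta\in\bigwedge^l\R^d$, then
\[
\EE\,\|a_Tu\Delta\|^{-1}\le T^{O(1)}e^{-T}\|\Delta\|^{-1}.
\]
\end{lem}

\begin{proof}
Let $\Delta_J$ be a coordinate of largest absolute value. Choose an index set $J'$ of size $l$ that contains the first block, avoids the last block, and whose part in the middle block contains or is contained in that of $J$. Every position in $(J'\smallsetminus J)\times(J\smallsetminus J')$ is then an entry of $A$ or $A'$. So $P(u)=(u\Delta)_{J'}$ is a polynomial, affine in each entry, one of whose coefficients is $\pm\Delta_J$. Integrating one variable at a time gives
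\[
\PP(|P|\le\delta\|\Delta\|)\ll\delta(1+|\log\delta|)^{O(1)}\qquad(\delta>0).
\]
The lemma follows because $\|a_Tu\Delta\|\ge\max(e^T|P(u)|,\,e^{-O(T)}\|\Delta\|)$.
\end{proof}

\subsection{A height function}
Let $\mathcal P_l(x)$ be the set of primitive subgroups of rank $l$ in $x$, each identified with the wedge of a basis. For every Euclidean norm on $\R^d$ we have \cite[Lemma 5.6]{EMM}
\begin{equation}\label{eq:submod}
\|\Delta\cap\Delta'\|\,\|\Delta+\Delta'\|\le\|\Delta\|\,\|\Delta'\|.
\end{equation}
Here the sum is replaced by its primitive closure, and the zero subgroup has norm $1$.

Let $0<\Theta<1$ and $\theta_l=\Theta^{l(d-l)}$. Then $\theta_l^2\le\Theta^2\theta_{l-j}\theta_{l+j}$ for $j\ge1$. Let $\mathcal A_l(Z)$ be the set of $x\in X_d$ such that $\|\Delta\|_Z\le\theta_l$ for some $\Delta\in\mathcal P_l(x)$. Define
\[
F^+(x)=\sum_{l=1}^m\sum_{Z\in\cZ_-}\frac{\mathbf 1_{\mathcal A_l(Z)}(x)}{\Pi(Z)},\qquad
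F^0(x)=\sum_{m<l<d-n}\ \max_{\Delta\in\mathcal P_l(x)}\frac{\theta_l}{\|\Delta\|}.
\]
Let $F^-$ be the function $F^+$ of the dual flow, transported by duality, and put
\[
F=1+F^++F^0+F^-:X_d\to[1,\infty].
\]
Since $\|\Delta\|_Z\ge\|\Delta\|$ for $Z\in\cZ_-$, the functions $F^\pm$ vanish on any given compact set once $\Theta$ is small enough. Then $F$ is bounded on that set. Moreover,
\begin{equation}\label{eq:dominate}
\theta_l/\|\Delta\|\ll F(x)\qquad(\Delta\in\mathcal P_l(x),\ 0\le l\le d),
\end{equation}
with a constant independent of $\Theta$. For $1\le l\le m$ and $\|\Delta\|\le\theta_l$, this follows by taking every $Z_i$ to be $(\|\Delta\|/\theta_l)^{1/l}$ rounded up to a power of $e$. For $d-n\le l<d$ it follows by duality. The remaining cases are immediate.

\begin{prop}\label{prop:margulis}
If $\Theta$ is sufficiently small in terms of $T$, then there is $C_T<\infty$ such that
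\[
\EE\,F(a_Tux)\le T^{O(1)}e^{-T}F(x)+C_T\qquad(x\in X_d).
\]
The exponent of $T$ does not depend on $\Theta$.
\end{prop}

\begin{proof}
The expectation of $F^+(a_Tux)$ is the sum of the terms $\PP(a_Tux\in\mathcal A_l(Z))/\Pi(Z)$. The finitely many terms with $\min Z>e^{-2T}$ are absorbed in $C_T$. Consider one of the other terms. The maps $u^{\pm1}$ are bounded for the norm $\|\cdot\|_Z$, uniformly in $Z$. So only subgroups $\Delta\in\mathcal P_l(x)$ with $\|\Delta\|_Z\le e^{O(T)}\theta_l$ can cause the event.

If there is at most one such subgroup, apply Lemma \ref{lem:low} to $\Delta/\theta_l$. Each $Z'$ is used by $O(T^m)$ values of $Z$, so these terms total at most $T^{O(1)}e^{-T}F^+(x)$.

Suppose there are two such subgroups. By \eqref{eq:submod} and the smallness of $\Theta$, their intersection or their sum is a subgroup $\Delta''$ of some rank $l'\ge1$ with
\[
\|\Delta''\|_Z\le\Theta^{1/2}\theta_{l'}.
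\]
We bound the term by $1/\Pi(Z)$. If $l'\le m$, then $x\in\mathcal A_{l'}(e^{-T}Z)$, and such terms total $O(e^{-T}F^+(x))$. If $l'>m$, then $\|\Delta''\|\le\Pi(Z)(\min Z)\|\Delta''\|_Z$, so \eqref{eq:dominate} gives
\[
1/\Pi(Z)\ll\Theta^{1/2}F(x)\min Z.
\]
Since $\sum_{Z\in\cZ_-}\min Z<\infty$, such terms total at most $e^{-T}F(x)$. This deals with $F^+$, and by duality with $F^-$.

For a summand of $F^0$, let $\Delta\in\mathcal P_l(x)$ have least norm. If $a_Tu\Delta$ has least norm in $\mathcal P_l(a_Tux)$ for every $u\in B_0(1)$, apply Lemma \ref{lem:middle}. Otherwise a second subgroup of rank $l$ has norm at most $e^{O(T)}\|\Delta\|$. Then \eqref{eq:submod} and \eqref{eq:dominate} give $\theta_l/\|\Delta\|\le e^{O(T)}\Theta F(x)$. So the summand at $a_Tux$ is at most $e^{O(T)}\Theta F(x)\le e^{-T}F(x)$.
\end{proof}

\subsection{Covering the orbits that diverge on average}
Given $T$ and $\varepsilon$, let $\cE_N(\delta)$ be the set of $x\in X_d$ such that $\lambda_1(a_{kT}x)>\delta$ for at most $\varepsilon N$ integers $k$ with $0\le k<N$.

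\begin{prop}\label{prop:measure}
For every compact $\mathcal K\subset X_d$ and every $\eta>0$ there are $T,\varepsilon,\delta,C>0$ such that, for all $x\in\mathcal K$ and $N\ge1$, the set
\[
\{u\in B_0(1/2):ux\in\cE_N(\delta)\}
\]
has measure at most $Ce^{-(1-\eta)NT}$.
\end{prop}

\begin{proof}
Choose $T$ so large that the coefficient of $F(x)$ in Proposition \ref{prop:margulis} is at most $\gamma/2$, where $\gamma=e^{-(1-\eta/2)T}$. Choose $\Theta$ so that the proposition applies and $F$ is bounded on $\mathcal K$. By \eqref{eq:dominate}, there is $\delta_0>0$ such that
\[
\EE F(a_Tuy)\le\gamma F(y)\qquad\text{when }\lambda_1(y)\le\delta_0.
\]
Since $F\ge1$, we also have $\EE F(a_Tuy)\le C_1\gamma F(y)$ for all $y$, for some $C_1\ge1$.

Let $u_0,u_1,\dots$ be independent and uniform in $B_0(1)$. Put $x_0=x$ and $x_{k+1}=a_Tu_kx_k$, and let $\nu_N$ count the $k<N$ with $\lambda_1(x_k)>\delta_0$. Then $\gamma^{-N}C_1^{-\nu_N}F(x_N)$ is a supermartingale. Hence, for small $\varepsilon$,
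\[
\PP(\nu_N\le\varepsilon N)\le F(x)\gamma^NC_1^{\varepsilon N}\le F(x)e^{-(1-\eta)NT}.
\]

Now put $w=(a_{-(N-1)T}u_{N-1}a_{(N-1)T})\cdots(a_{-T}u_1a_T)$. It is independent of $u_0$, and uniformly close to $I$ because $T$ is large. So the law of $wu_0$ has density $2^{-\dim U}$ on $B_0(1/2)$. For $k<N$, the lattices $a_{kT}wu_0x$ and $x_k$ differ by a uniformly bounded element of $U$. Thus, if $\delta$ is a small multiple of $\delta_0$, then $wu_0x\in\cE_N(\delta)$ implies $\nu_N\le\varepsilon N$.
\end{proof}

\begin{cor}\label{cor:upper}
The set of lattices that diverge on average has packing dimension at most $\dim X_d-\kappa$. For every $x\in X_d$, the set of $u\in U$ such that $ux$ diverges on average has packing dimension at most $\dim U-\kappa$.
\end{cor}

\begin{proof}
We treat the two statements together. In the first, $L=G$ acts on $X_d$. In the second, $L=U$ acts on itself, and $\cE_N(\delta)$ stands for its preimage under $u\mapsto ux$.

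Fix $\eta>0$, a compact subset $\mathcal C$ of the space, and a compact neighbourhood $\mathcal C'$ of $\mathcal C$. By Proposition \ref{prop:measure}, there are $T,\varepsilon,\delta$ such that $\cE_N(\delta)\cap\mathcal C'$ has Haar measure $O(e^{-(1-\eta)t})$, where $t=NT$. For $X_d$ this uses Fubini's theorem, and for $U$ it uses a finite cover by right translates of $B_0(1/2)$. From here on, constants may depend on everything except $N$.

Put $\rho=e^{-\chi_*t}$ and $P=\{g\in L:|g|_0\le\rho,\ |g|_t\le1\}$. By a volume comparison, the ball $\{g\in L:|g|_0\le\rho\}$ is covered by
\[
O\Big(\prod_{\chi\ge\chi_*}e^{(\chi-\chi_*)t}\Big)
\]
left translates of $PP^{-1}$. The conjugates $a_{t'}PP^{-1}a_{-t'}$, $0\le t'\le t$, are uniformly bounded. Hence $PP^{-1}\cE_N(c\delta)\subset\cE_N(\delta)$ for some constant $c>0$. By invariance of Haar measure and \eqref{eq:kappa2}, for large $N$ the $\rho$-neighbourhood of $\cE_N(c\delta)\cap\mathcal C$ has measure
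\[
\ll\exp\Big(-(1-\eta)t+\sum_{\chi\ge\chi_*}(\chi-\chi_*)t\Big)=\rho^{\,\kappa-\eta/\chi_*}.
\]
The scales $\rho$ form a geometric sequence. So for every $N_0$, the set $\mathcal C\cap\bigcap_{N\ge N_0}\cE_N(c\delta)$ has upper box dimension at most $\dim L-\kappa+\eta/\chi_*$. These countably many sets contain every point of $\mathcal C$ that diverges on average. Packing dimension is countably stable and bounded by upper box dimension. Letting $\eta\to0$ and exhausting the space by compact sets completes the proof.
\end{proof}

By Lemma \ref{lem:escape}, every $\alpha$-divergent lattice diverges on average. Since $\dim_H\le\dim_P$, Corollaries \ref{cor:lower} and \ref{cor:upper} prove Theorems \ref{thm:main} and \ref{thm:matrices}.

\end{document}
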